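\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Af{{\mathbb A}}
\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Fl{{\mathcal F\ell}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SL{\operatorname{SL}}
\newcommand\res{\operatorname{res}}

\begin{document}

\title[The Basic Locus and Anisotropic Groups]{The Basic Locus and the Cohomology of Anisotropic Groups with Finite Coefficients}
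\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lefschetz theorem for the basic locus of a symplectic or unitary Shimura variety, valid at every prime and level, and use it to compare the cohomology of inner forms. In a range of degrees, and for all but finitely many $\ell$, the mod $\ell$ cohomology of the group of rational points is free over the tautological ring, with a quotient independent of the inner form. A version relative to the adelic points holds for every $\ell$ and extends the Margulis--Platonov conjecture to higher degrees. The results include the unitary groups of division algebras of even degree $n$ over CM fields, in degrees up to about $n/2$.
\end{abstract}
\maketitle

\section{Introduction}

The moduli space $\mathcal A_g$ of principally polarized abelian varieties has two simpler companions. One is its compact dual, whose cohomology is the tautological ring. The other appears only in characteristic $p$: it is the set of superspecial points, a class set of a definite quaternion unitary group. Both are central to the work of Ekedahl and van der Geer \cite{EG}. They show that the classes of the E-O strata deform the Schubert classes. They also count components of strata by cutting with ample sections until only a graph of lattices for the definite group is left.

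That count concerns $H^0$. We shall show that, once Hecke correspondences are taken into account, the two companions together determine the cohomology with finite coefficients in a range of degrees that grows with $g$. Our argument needs no assumption on the reduction at $p$. It therefore applies at the primes where a division algebra ramifies, and this is the source of its main applications.

Let $F$ be a totally real field and $E/F$ a CM extension. Let $G$ be the special unitary group of a central simple $E$-algebra of degree $n$ with an involution of the second kind. For the moment take $n$ even and put $m=n/2-2$. Let $I$ be any such group of the same degree that is compact at all real places, for instance the group of the unit hermitian form on $E^n$. Write $R_G$ for the mod $\ell$ cohomology ring of the compact dual of $G$. Our first result (Theorem \ref{comparison}) is that for all but finitely many primes $\ell$
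\[
H^*(G(F),\FF_\ell)\cong R_G\otimes H^*(I(F),\FF_\ell)
\qquad\text{in degrees}\le m .
\]
The same holds for $S$-arithmetic groups once $S$ is large enough, and the exceptional $\ell$ depend neither on $S$ nor on the level. For $G=\Sp_{2g}$ we get the same formula in degrees less than $\lfloor g/2\rfloor$, with $I$ the group attached to the superspecial points.

At the exceptional primes the local groups can have cohomology of their own, and this should be removed. So let $G_P$ be the product of the local groups above a finite set $P$ of primes, and consider
\[
\Hc^*(G)=\varinjlim_P H^*\bigl(G(F),C^\infty(G_P,\FF_\ell)\bigr).
\]
This ring measures the difference between the abstract cohomology of $G(F)$ and the continuous cohomology of the $G_P$. Our second result (Theorem \ref{germ}) says that for \emph{every} $\ell$ it is free over $R_G$ in degrees less than $m$, with a quotient independent of $G$. Both results rest on a third (Theorem \ref{finite}). If $b\le m$ and $S$ contains $b+1$ suitable primes, then the direct limit of $H^b(\Gamma,\FF_\ell)$ over a $P$-adic tower of $S$-congruence subgroups $\Gamma$ is finite-dimensional.

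With real coefficients the cohomology of $G(F)$ was found by Borel and Yang \cite{BY}. With finite coefficients, degree one is governed by the Margulis--Platonov conjecture on normal subgroups of $G(F)$. It was long open for the groups considered here (see \cite{PR2}), and a proof has recently been given in the preprint \cite{OA}. By \cite[\S9]{PR} it implies $\Hc^1(G)=0$. We make no use of it. In higher degrees one has homological stability for groups of large $F$-rank, and for $\SL_N(\ZZ)$ the finiteness statement in a stable range is due to Calegari and Emerton \cite{CE}. The unitary group of a division algebra has no unipotent elements and belongs to no evident stable family, and we know of no earlier result of this kind for it. Comparisons of torsion cohomology between inner forms were studied by Calegari and Venkatesh \cite{CV} for hyperbolic $3$-manifolds.

The idea of trading a real invariant for a $p$-adic one goes back to Cherednik \cite{Ch}, see also \cite{RZ,Va}. In those cases the whole variety is uniformized. Here only the basic locus is, and a Lefschetz theorem has to bridge the gap. At a good prime one could cut with the Hasse invariants of Boxer \cite{Bo} and Goldring and Koskivirta \cite{GK}. At an arbitrary prime we cut instead with the coordinates of Scholze's Hodge--Tate period map \cite{Sch}. Complete intersections in the flag variety that avoid the non-basic locus then take the place of the skeleton of \cite{EG}.

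Our results have definite limits. For odd $n$ the range is governed by the largest proper divisor of $n$, so we prove nothing when $n$ is prime. We do not treat quadratic extensions that are not CM, and we do not claim that the range is optimal.

\medskip\noindent\emph{Conventions.}
We treat two cases together.
\begin{itemize}
\item In case A, a \emph{form} is an inner form over $F$ of the quasi-split group $\SU_n$ of $E/F$, and $h$ is the largest proper divisor of $n$.
\item In case C, we have $F=\QQ$, a \emph{form} is an inner form of $\Sp_{2g}$ that is split or compact over $\mathbb R$, and $h=\lceil (g+1)/2\rceil$.
\end{itemize}
We put $m=h-2$ and assume $m\ge1$. A form is \emph{definite} if it is compact at all real places. A finite place of $F$ is \emph{split} if we are in case A and it splits in $E$, and \emph{unsplit} otherwise. Every form is isotropic at an unsplit place. A rational prime is \emph{auxiliary} if it lies below an unsplit place.

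We write $G_p=G(F\otimes\QQ_p)$ and $G_P=\prod_{p\in P}G_p$. The group of finite adelic points is $G(\Af)$, and $G(\Af^P)$ is its part away from $P$. Cohomology has coefficients in $\Lambda=\FF_\ell$ for an arbitrary prime $\ell$, unless others are shown. Tate twists are trivialized, and the cohomology of a locally profinite group is that of smooth representations.

\section{Inner Forms and Newton Points}

In this preparatory section we separate the group theory from the geometry.

\subsection{Interchanges}
We regard forms as inner twists of the quasi-split group. Put $\Delta=\ZZ/\gcd(2,n)$ in case A and $\Delta=\ZZ/2$ in case C. A form has a local invariant in $\ZZ/n$ at each split place and one in $\Delta$ at each unsplit place. A form is determined by its localizations. A family of local forms, almost all quasi-split, comes from a form precisely when the sum of their images in $\Delta$ is zero (\cite[\S2]{Ko}). Replacing the compact group at a real place by $\SU(a,n-a)$ changes this sum by $a$. In case C the same holds for $\Sp_{2g}(\mathbb R)$, with $a=1$.

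For each indefinite form $G$ we fix a Shimura datum of PEL type whose derived group is $\operatorname{Res}_{F/\QQ}G$.

\begin{definition}
An \emph{interchange} of $G$ at $p$ is an isomorphism $\iota\colon\CC\to\CC_p$. It assigns a place above $p$ to each real place of $F$. The places assigned to the non-compact real places are called \emph{active}.

The \emph{partner} of $G$ is the definite form $I$ given by the derived group of self-quasi-isogenies of a basic point (\cite[Ch.~6]{RZ}). It agrees with $G$ at the inactive finite places. At the active ones it is the twist of $G$ by the basic class.

The interchange is \emph{admissible} if, at each split active place $v$, we have $I(F_v)\cong\SL_k(D)$ with $D$ a division algebra and $k\ge h$.
\end{definition}

Suppose that $G$ has just one non-compact real place, with signature $(a,n-a)$ in case A. Any finite place $v$ can then be made the active one, and passing to the partner changes the invariant at $v$ by $\pm a$. If $v$ is split, the sign is reversed by composing $\iota$ with complex conjugation.

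\begin{lemma}\label{chains}
i) An indefinite form has, at infinitely many primes, an interchange all of whose active places are unsplit.

ii) Let $I$ be a definite form, $w$ an unsplit place and $v\ne w$ a finite place. There is an indefinite form $G$, agreeing with $I$ at the finite places other than $w$, with two admissible interchanges. The first has $w$ as its only active place and has partner $I$. The second has $v$ as its only active place.

iii) Any two forms are joined by a chain in which, of any two neighbours, one is the partner of the other for an admissible interchange.
\end{lemma}
\begin{proof}
Part i) is clear in case C. In case A take the primes whose Frobenius in the Galois closure of $E$ is complex conjugation.

For ii) choose a real place and an integer $a$ with $0<a<n$ (or $a=1$ in case C). If $v$ is split we require that the invariant of $I$ at $v$ be congruent to $a$ modulo $h$. This is possible because $n\ge2h$. Changing $I$ at the real place and compensating at $w$ gives $G$. The partner with $w$ active agrees with $I$ away from $w$. It then agrees at $w$ as well, so it equals $I$. The second interchange is admissible for the right choice of sign.

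For iii) we may assume by i) that both forms are definite. If $I$ has a non-zero invariant at a split place $v$, take that invariant for $a$ in ii). The second partner is then split at $v$ and agrees with $I$ at the other split places. We are thus reduced to two definite forms that differ only at unsplit places. The number of these places is even. Part ii) with $a$ odd changes the invariants at any two of them and at no other finite place.
\end{proof}

\subsection{Newton points}
We write $2\rho$ for the sum of the positive roots. The number $\langle2\rho,\nu\rangle$ is an integer for every Newton point $\nu$.

\begin{lemma}\label{newton}
Let $v$ be active for an admissible interchange, and let $\nu$ be the Newton point of a non-basic $\sigma$-conjugacy class of the adjoint group over $F_v$. If $v$ is split, assume that this class has the same Kottwitz invariant as the basic class of the interchange. Then $\langle2\rho,\nu\rangle\ge h$.
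\end{lemma}
\begin{proof}
Twisting by a basic class, we may pass to the quasi-split group. We can then lift the class to $\mathrm{GL}_n$, $\mathrm U_n$ or $\mathrm{GSp}_{2g}$.

Let $v$ be split. We get an isocrystal of rank $n$ and degree $\delta$, where $\gcd(\delta,n)=k\ge h$. If $(r,e)$ is a break point of its polygon, then
\[
\langle2\rho,\nu\rangle\ge\sum_{i\le r<j}(\nu_i-\nu_j)=ne-r\delta ,
\]
and this is a positive multiple of $k$.

Let $v$ be unsplit. The entries of $\nu$, normalized to have sum zero, are symmetric about $0$. Let $\nu_1\ge\dots\ge\nu_r$ be the positive ones. The number $e=2\sum_{i\le r}\nu_i$ is the pairing of $\nu$ with a rational character of its centralizer, so it is a positive integer. By Chebyshev's sum inequality we have in case A
\[
\langle2\rho,\nu\rangle=2\sum_{i\le r}(n+1-2i)\nu_i\ge(n-r)e\ge n/2,
\]
and in case C
\[
\langle2\rho,\nu\rangle=2\sum_{i\le r}(g+1-i)\nu_i\ge(2g+1-r)e/2\ge(g+1)/2.\qedhere
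\]
\end{proof}

\subsection{Cohomology in towers}
Let $P$ and $S$ be disjoint finite sets of primes and $K\subset G(\Af^{P\cup S})$ a compact open subgroup. Put $L=G_S\times K$ and
\[
\Hc^*_{P,S}(G)=H^*\bigl(G(F),C^\infty(G(\Af)/L,\Lambda)\bigr).
\]
We suppress $K$ from the notation, and always assume that $S$ contains an auxiliary prime. Strong approximation and the finiteness properties of $S$-arithmetic groups (\cite{BS}) give
\[
\Hc^b_{P,S}(G)=\varinjlim_W H^b\bigl(G(F)\cap(W\times L)\bigr),
\]
where $W$ runs over the compact open subgroups of $G_P$. This is a smooth representation of $G_P$. It is admissible, being a subquotient of a finite sum of copies of $C^\infty(W,\Lambda)$.

For $G$ definite, $\Hc^*_{P,S}(G)$ is the $L$-equivariant cohomology of the profinite set $G(F)\backslash G(\Af)$. For $G$ indefinite, it is the $L$-equivariant \'etale cohomology of the connected Shimura variety $X=\varprojlim X_U$ of infinite level. This follows from Artin's comparison theorem and the contractibility of the symmetric space.

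For $q\in S$ we have the Hochschild--Serre spectral sequence
\begin{equation}\label{HS}
H^a\bigl(G_q,\Hc^j_{P\cup\{q\},S\setminus\{q\}}(G)\bigr)\Longrightarrow\Hc^{a+j}_{P,S}(G).
\end{equation}
There is a similar one, with $K_q$ in place of $G_q$, when $q\notin P\cup S$ and $K=K_q\times K^q$.

We shall use three standard facts. The action on the building shows that the cohomology of $L$ commutes with filtered direct limits. It also shows that $G_q$, like $K_q$, has finite cohomology groups with finite coefficients. Finally, $G(F_v)$ has no proper subgroup of finite index when $G$ is isotropic at $v$.

\section{A Lefschetz Theorem at Infinite Level}

Let $(X_i^*)$ be a tower of irreducible normal projective varieties of dimension $d$ over $\CC_p$, with finite surjective transition maps. Let $X_i\subseteq X_i^*$ be smooth open subsets that are inverse images of one another, and let $\omega$ be an ample line bundle. We assume that the data at each level are defined over a finite extension of $\QQ_p$. We use the same letters for the associated adic spaces.

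Let $s_0,\dots,s_N$ be sections of $\omega$ at infinite level. By this we mean that, over the members of a finite affinoid covering, they are uniform limits of sections of finite level. We assume that they have no common zero, and we write $\|s\|=\max_k|s_k|$.

Fix $r<d$ and let $Z\subseteq\varprojlim|X_i^*|$ be the zero set of $s_1,\dots,s_r$. Its cohomology $H^b(Z)$ is the direct limit of that of its quasi-compact open neighbourhoods of finite level (\cite[\S14]{Sch2}). We want to compare it with the cohomology of the varieties $X_i$. There are two difficulties: the $s_k$ are not algebraic, and discs are not acyclic when $\ell=p$.

\subsection{Approximation}
The lifting argument in the next proof is of the kind used by Keel \cite{Ke}.

\begin{lemma}\label{approx}
For each $\kappa\ge1$ there are an index $i$, an integer $e>0$ and sections $t_k\in H^0(X_i^*,\omega^e)$ such that $|t_k-s_k^e|\le|p|^\kappa\|s\|^e$ everywhere.
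\end{lemma}
\begin{proof}
At some level choose a finite affinoid covering $(V_\alpha)$ and sections $s_{k,\alpha}$ on $V_\alpha$ with $|s_{k,\alpha}-s_k|\le|p|\,\|s\|$. We may take them to be defined over a finite extension of $\QQ_p$.

Start with a projective model on which a power of $\omega$ extends to an ample bundle. After an admissible blowing-up and normalization we get a projective model $\mathfrak X$ on which the $V_\alpha$ come from open subsets and the $s_{k,\alpha}$ generate a line bundle $\Lc$ extending $\omega$. The $s_{k,\alpha}$ glue modulo $p$, so $\Lc$ is nef.

There is an ample bundle $\mathcal A$ on $\mathfrak X$ whose generic fibre is a power $\omega^a$. Thus $\Lc^a=\mathcal A(D)$ with $D$ a vertical divisor. Adding a multiple of $\operatorname{div}(p)$, we may assume $D\ge\operatorname{div}(p^\kappa)$. By Fujita's vanishing theorem over a noetherian base (\cite[Thm.~1.5]{Kr}) there is a $b\ge1$ with $H^1(\mathcal A^b\otimes\Lc^j)=0$ for all $j\ge0$. Hence
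\[
H^0(\mathfrak X,\Lc^e)\longrightarrow H^0(bD,\Lc^e)
\]
is surjective for $e\ge ab$.

For $e=p^u$ the sections $s_{k,\alpha}^e$ agree with each other, and with $s_k^e$, modulo $p^{u+1}$. For large $u$ they therefore define a section on $bD$, and we let $t_k$ be a lift of it.
\end{proof}

\begin{lemma}\label{discs}
Let $f_u\colon D_u\to T$, for $u_0\le u\le u_0+\delta$, be nested spaces over a rigid space $T$. Suppose that locally on $T$ they are concentric closed polydiscs of radius $|p|^u$ and dimension $k$. If $\delta\ge3k$, then the restriction map
\[
Rf_{u_0*}\Lambda\longrightarrow Rf_{(u_0+\delta)*}\Lambda
\]
factors through a retraction $Rf_{u_0*}\Lambda\to\Lambda$.
\end{lemma}
\begin{proof}
A closed disc over a complete algebraically closed field has $H^j=0$ for $j\ge2$, and $H^1$ is its group of units modulo $\ell$-th powers (\cite[\S6.1]{Be}). A unit becomes an $\ell$-th power when the radius is multiplied by $|p|^3$, by the binomial series. The sheaves $R^jf_{u*}\Lambda$ can be computed on geometric fibres (\cite{Hu}). So for a trivial family with $k=1$, restriction from $D_u$ to $D_{u+3}$ factors through the zero section.

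Shrinking one coordinate at a time gives the same for trivial families and all $k$. In general, restriction from $D_u$ to $D_{u+3}$ is therefore zero on the cohomology sheaves of $\tau_{\ge1}Rf_{u*}\Lambda$. These lie in degrees $1,\dots,k$, so a composite of $k$ such restrictions is zero on $\tau_{\ge1}$ in the derived category. This gives the factorization. It is a retraction because it is the identity in degree $0$.
\end{proof}

\subsection{The theorem}
\begin{theorem}\label{lefschetz}
i) The space $Z$ is connected.

ii) If $Z$ lies over the $X_i$, then the map
\[
\varinjlim_iH^b(X_i)\longrightarrow H^b(Z)
\]
is bijective for $b<d-r$.
\end{theorem}
\begin{proof}
Let $V$ be a quasi-compact open neighbourhood of $Z$ of finite level. After dividing $s_1,\dots,s_r$ by a high power of $p$, we may assume that $V$ contains every point where $|s_j|<\|s\|$ for $1\le j\le r$. Put $\delta=3r(N+1)$ and $\kappa=1+2\delta$, and choose the $t_k$ as in Lemma \ref{approx}. We are free to increase the level $i$ afterwards. For $1\le u\le\kappa$ let
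\[
T(u)=\{x\in X_i^*:\ |t_j(x)|\le|p|^u\|t(x)\|\ \text{ for }1\le j\le r\}.
\]
Since $\|t\|=\|s\|^e$, these are neighbourhoods of $Z$ contained in $V$.

Let $A(u)$ be the polydisc of matrices $z=(z_{jk})$ with $|z_{jk}|\le|p|^u$. Define $\Sc(u)\subseteq A(u)\times X_i^*$ by the equations
\[
t_j+\sum_kz_{jk}t_k=0\qquad(1\le j\le r),
\]
and write $S_z$ for its fibre over $z$. The image of $\Sc(u)$ in $X_i^*$ is $T(u)$. Where $|t_k|$ is maximal we can solve for the $z_{jk}$. So over $T(\kappa)$ the $\Sc(u)$ form a nested family as in Lemma \ref{discs}.

Each $S_z$ is cut out by $r<d$ ample sections on an irreducible projective variety, so it is connected. If $z$ and $z'$ differ in one row only, then $S_z$ meets $S_{z'}$, because $r+1\le d$. Hence $T(1)$ is connected at every level. As $V$ was arbitrary, this proves i).

For ii) we may take $V\subseteq X_i$. Let $\jmath$ be the inclusion of $X_i$ in $X_i^*$. The complement $X_i^*\setminus S_z$ is a union of $r$ affine open sets. By Artin's vanishing theorem $H^a(X_i^*\setminus S_z,\jmath_!\Lambda)=0$ for $a\ge d+r$. By Poincar\'e duality this says that
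\begin{equation}\label{weak}
H^b(X_i,S_z)=0\qquad\text{for }b\le d-r .
\end{equation}
This holds for every geometric point $z$. A class on $X_i$ that vanishes on $V$ vanishes on $S_0$, so \eqref{weak} gives injectivity.

Now let $y\in H^b(V)$ with $b<d-r$. By \eqref{weak} we may subtract a class from $X_i$ and assume that $y$ vanishes on $S_0$. It is enough to show that $y$ then vanishes on $T(\kappa)$. Proper base change for $\Sc(u)\to A(u)$, together with \eqref{weak}, gives
\[
H^b(\Sc(u))=\bigoplus_aH^a(A(u))\otimes H^{b-a}(X_i).
\]
The pullback of $y$ to $\Sc(1)$ has no component with $a=0$. By Lemma \ref{discs} for the discs $A(u)$, it vanishes on $\Sc(1+\delta)$. By the same lemma over $T(\kappa)$, the cohomology of $T(\kappa)$ injects into that of its inverse image in $\Sc(1+\delta)$. Hence $y$ vanishes on $T(\kappa)$.
\end{proof}

\section{The Basic Locus}

\subsection{Uniformization}
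Fix an admissible interchange of $G$ at $p$, with partner $I$. Put
\[
J=I_p,\qquad Y=I(F)\backslash I(\Af),
\]
and let $J^{\rm act}$ be the product of the factors of $J$ at the active places. All of these factors are isotropic. We view $X=\varprojlim X_U$ over $\CC_p$ and let $d$ be its dimension.

The compact dual of $G$ is a product of Grassmannians in case A and a Lagrangian Grassmannian in case C. Its cohomology ring $R_G$ is generated by the Chern classes of the tautological bundles. These bundles correspond to the summands of the Hodge bundle on $X$ cut out by primitive idempotents, and to their duals. We call the polynomials in the Chern classes of these summands \emph{tautological classes}. They are defined $G(\Af)$-equivariantly. For a definite form we put $R_G=\Lambda$.

The next theorem collects the known results that we need.

\begin{theorem}\label{known}
There is a diamond $M$ over $\CC_p$, with commuting actions of $G_p$ and $J$, that has the following properties.

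i) The Hodge--Tate period map $\pi\colon M\to\Omega$ is a $J$-torsor, and the de Rham period map $\pi'\colon M\to\Omega'$ is a $G_p$-torsor. Here $\Omega\subseteq\Fl$ and $\Omega'\subseteq\Fl'$ are open subsets of two copies of the compact dual.

ii) The complements of $\Omega$ and $\Omega'$ are finite unions of non-basic Newton strata. The stratum with Newton point $\nu$ has Krull dimension $d-\langle2\rho,\nu\rangle$. The classes occurring on $\Fl$ all have the Kottwitz invariant of the basic one.

iii) We have $M=M^{\rm act}\times\prod_vG(F_v)$, where $v$ runs over the inactive places above $p$. The space $M^{\rm act}$ is connected.

iv) There is a $G(\Af)$-equivariant map $\Theta\colon M\times Y\to X$ identifying $B=(M\times Y)/J$ with an open subspace of $X$. On $B$ the Hodge--Tate period map of $X$ is $\pi$. The summands of the Hodge bundle are, equivariantly, the pullbacks of the tautological bundles under $\pi$ and also under $\pi'$.
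\end{theorem}

Here $M$ is a fibre of the determinant map on the basic Rapoport--Zink space of infinite level. Fixing determinants is what replaces the similitude groups by $G$ and $I$.

For i) see \cite[Lectures 23, 24]{SW}. For ii) see \cite[\S4.2]{CS} and, for general groups, \cite[\S5]{CFS} and \cite{Sh}. Part iii) is the description of connected components in \cite{GLX}. We apply it to the dual tower, whose group $J^{\rm act}$ has no anisotropic factor. Part iv) is the uniformization theorem of \cite[Ch.~6]{RZ}, together with the compatibilities in \cite{CS}. For arbitrary $p$ see \cite{DHKZ1,DHKZ2}, and \cite{KMS} for the group of self-quasi-isogenies.

We also use Scholze's theorem \cite{Sch} that the Hodge--Tate period map extends to the limit of the minimal compactifications $X_U^*$. Its Pl\"ucker coordinates are sections at infinite level, in the sense of the previous section, of the determinant of the Hodge bundle. This follows by pullback from the Siegel case. The image lies in $\Fl$ because this is so on the dense interior.

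\subsection{Complete intersections in the period domains}
Embed $\Fl$ by a high power of the Pl\"ucker bundle of the Siegel flag variety. Its linear forms are then polynomials in the Pl\"ucker coordinates. Embed $\Fl'$ in the same way.

\begin{lemma}\label{sigma}
There is a smooth linear section $\Sigma$ of $\Fl$, of dimension $m+1$, contained in $\Omega$. If all active places are unsplit, there is also such a section $\Sigma'$ of $\Fl'$ contained in $\Omega'$.
\end{lemma}
\begin{proof}
By Theorem \ref{known} ii) and Lemma \ref{newton}, the strata in the complement of $\Omega$ have dimension at most $d-h$. The embedding extends to the standard smooth model of $\Fl$.

The specialization map to the special fibre of this model is closed, and chains of specializations lift along it. A lifted chain stays in one stratum, since the Newton point depends only on the rank one generization. So the complement of $\Omega$ specializes onto a closed subset of dimension at most $d-h$.

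By Bertini's theorem, a general linear section of the special fibre of dimension $h-1=m+1$ is smooth and misses this subset. Any lift of it will do. The proof for $\Omega'$ is the same.
\end{proof}

By the classical Lefschetz theorem, $H^a(\Sigma)=R_G^a=H^a(\Sigma')$ for $a\le m$.

Now let $P$, $S$ and $K$ be as before, with $p\in P$. We identify $G$ and $I$ at the inactive places. A geometric point $x$ of $M$ gives an $L$-equivariant map $\Theta(x,-)\colon Y\to X$, and so a ring homomorphism
\[
\res_x\colon\Hc^*_{P,S}(G)\longrightarrow\Hc^*_{P,S}(I).
\]
We fix a point $x$ over $\Sigma$ and write $\res=\res_x$.

\begin{proposition}\label{spectral}
i) There is a spectral sequence
\[
E_2^{a,j}=H^a\bigl(\Sigma,\underline{\Hc}^j_{P,S}(I)\bigr)
\]
whose abutment in degrees $\le m$ is $\Hc^*_{P,S}(G)$. The underline denotes the sheaf attached to a smooth representation of $J$ by the torsor $\pi$. The tautological classes act through $R_G\to H^*(\Sigma)$, and the kernel of $\res$ is the part of positive filtration.

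ii) The map $\res$ is invariant under $G(F_v)$ if $v$ is active, and equivariant if $v$ is an inactive place above $P$. Every $\res_x$ differs from $\res$ by the action of an element of $J$.

iii) In degrees $\le m$ the image of $\res$ contains the classes that come from the $(J^{\rm act}\times L)$-equivariant cohomology of $Y$.
\end{proposition}
\begin{proof}
Let $Z$ be the inverse image of $\Sigma$ in $\varprojlim X_U^*$. It is cut out by $r=d-m-1$ sections, so it is connected by Theorem \ref{lefschetz} i). The subset $Z\cap B$ is non-empty and open in $Z$. It is also closed, because $Y$ is compact and hence $B\to\Omega$ is proper. Therefore
\[
Z=(M|_\Sigma\times Y)/J=(M^{\rm act}|_\Sigma\times Y)/J^{\rm act}.
\]
In particular $Z$ avoids the boundary. By Theorem \ref{lefschetz} ii), the map $H^b(X)\to H^b(Z)$ is bijective for $b\le m$. As $Z$ is stable under $L$, the same holds for $L$-equivariant cohomology.

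We take the Leray spectral sequence of $[Z/L]\to\Sigma$. After pullback to $M$ this map is the projection from a product with $[Y/L]$. Since the cohomology of $L$ commutes with direct limits, its higher direct images are the sheaves stated. A section of such a sheaf is a $J$-equivariant locally constant function on $M|_\Sigma$. As $\Sigma$ is connected, it is determined by its value at $x$. This proves i).

For a fixed class $\alpha$, the function $x\mapsto\res_x(\alpha)$ is locally constant on $M$ for the same reason. So it is constant along $M^{\rm act}$, which gives ii). For iii), pull a class back along $[Z/L]\to[Y/(J^{\rm act}\times L)]$.
\end{proof}

\section{Finiteness in Congruence Towers}

We now use two interchanges of one group. The first carries a class from a definite form to a Shimura variety. The second shows that a prescribed local group cannot move that class very far.

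\begin{theorem}\label{finite}
Let $G$ be a form and $b\le m$. If $S$ contains at least $b+1$ auxiliary primes, then $\Hc^b_{P,S}(G)$ is finite-dimensional, for all $P$, $K$ and $\ell$.
\end{theorem}
\begin{proof}
We begin with an observation. Let $V$ be a smooth representation of $G(F_v)$ and $N$ a finite-dimensional subrepresentation. If an open subgroup acts trivially on $V/N$, then an open subgroup acts trivially on $V$. Indeed, a compact open subgroup acting trivially on $N$ and on $V/N$ acts on $V$ through $\operatorname{Hom}(V/N,N)$. Its $\ell$-th powers then act trivially, and they generate an open subgroup.

We use induction on $b$, for all forms at once. For $b=0$ the space is $\Lambda$, by strong approximation. Let $b\ge1$ and consider first a definite form $I$. By admissibility it is enough to show, for each place $v$ above $P$, that an open subgroup of $I(F_v)$ acts trivially on $\Hc^b_{P,S}(I)$.

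Choose an auxiliary prime $q\in S$ and an unsplit place $w$ above it. Put $P'=P\cup\{q\}$ and $S'=S\setminus\{q\}$. The set $S'$ contains at least $b$ auxiliary primes. So by induction $\Hc^j_{P',S'}$ is finite-dimensional for every form and every $j<b$. By \eqref{HS} the map
\begin{equation}\label{drop}
\Hc^b_{P,S}(I)\longrightarrow\Hc^b_{P',S'}(I)
\end{equation}
then has a finite-dimensional kernel.

Let $G$ be the form attached to $I$, $w$ and $v$ by Lemma \ref{chains} ii). Apply Proposition \ref{spectral} to its first interchange. We find that the image of \eqref{drop} is contained in the image of an $I(F_v)$-equivariant map
\[
\Hc^b_{P',S'}(G)\longrightarrow\Hc^b_{P',S'}(I).
\]

Now apply the proposition to the second interchange, with partner $I'$. Let $N$ be the kernel of
\[
\res\colon\Hc^b_{P',S'}(G)\longrightarrow\Hc^b_{P',S'}(I').
\]
It is filtered by subquotients of the groups $H^a(\Sigma,\underline{\Hc}^{\,b-a}_{P',S'}(I'))$ with $a\ge1$. These are cohomology groups of a projective variety with finite locally constant coefficients, so $N$ is finite-dimensional. Since $v$ is active, $G(F_v)$ preserves $N$ and acts trivially on the quotient by it.

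By the observation, an open subgroup of $G(F_v)=I(F_v)$ acts trivially on $\Hc^b_{P',S'}(G)$. It then acts trivially on the image of \eqref{drop}. A second use of the observation settles the definite case.

Finally let $G$ be indefinite. By Lemma \ref{chains} i) it has an admissible interchange at a prime $q\notin P\cup S$ with $K=K_q\times K^q$. The definite case and Proposition \ref{spectral} i) show that $\Hc^j_{P\cup\{q\},S}(G)$ is finite-dimensional for $j\le b$. The Hochschild--Serre spectral sequence for $K_q$ finishes the proof.
\end{proof}

\begin{remark}
It follows that $G(F_v)$ acts trivially on these spaces at every isotropic place above $P$. It also follows that the $b$-th mod $\ell$ Betti number stays bounded in a tower of principal congruence subgroups with levels supported on $P$. This is so even when $\ell\in P$.
\end{remark}

\section{Tautological Rings}

Let $H$ be a graded algebra over $R_G$, at least in degrees $\le b$, and put $\overline H=H/R_G^{>0}H$. We say that $H$ is \emph{free through degree $b$} if lifting a homogeneous basis of $\overline H$ gives a bijection $R_G\otimes\overline H\to H$ in degrees $\le b$.

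From now on $S$ contains at least $m+1$ auxiliary primes. By Theorem \ref{finite}, the group $J^{\rm act}$ acts trivially on $\Hc^j_{P,S}(I)$ for $j\le m$. The spectral sequence of Proposition \ref{spectral} therefore becomes
\begin{equation}\label{SS}
E_2^{a,j}=R_G^a\otimes\Hc^j_{P,S}(I)\Longrightarrow\Hc^{a+j}_{P,S}(G)\qquad(a+j\le m).
\end{equation}
Suppose that $\res$ is surjective in degrees $\le b$, where $b\le m$. The Leray--Hirsch argument then shows that $\Hc^*_{P,S}(G)$ is free through degree $b$. It also shows that $\res$ identifies $\overline\Hc^*_{P,S}(G)$ with $\Hc^*_{P,S}(I)$ in those degrees. What remains is to prove surjectivity.

\subsection{Almost all coefficients}
Let $G$ and $G'$ be two forms. Join them by a chain as in Lemma \ref{chains} iii), and let $P$ be the set of primes of its interchanges. The chain identifies $G(\Af^P)$ with $G'(\Af^P)$. Call $\ell$ \emph{good} if, for each form $G''$ of the chain, it divides the pro-order of no compact subgroup of $G''_P$. All but finitely many primes are good.

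\begin{theorem}\label{comparison}
Let $\ell$ be good.

i) Let $S$ be a finite set of primes, disjoint from $P$, containing at least $m+1$ auxiliary primes. For any level $K$ put
\[
\Gamma=G(F)\cap(G_{P\cup S}\times K),\qquad \Gamma'=G'(F)\cap(G'_{P\cup S}\times K).
\]
Then $H^*(\Gamma)$ and $H^*(\Gamma')$ are free through degree $m$ over $R_G$ and $R_{G'}$ respectively. In degrees $\le m$ there is an isomorphism of rings $\overline H^*(\Gamma)\cong\overline H^*(\Gamma')$.

ii) The same holds for the groups $G(F)$ and $G'(F)$.
\end{theorem}
\begin{proof}
It is enough to treat one interchange of the chain, between $G$ and its partner $I$.

On a finite-dimensional smooth representation of $G_P$ the isotropic factors act trivially. They have no higher cohomology, since they act on their buildings with a simplex as quotient and with stabilizers of pro-order prime to $\ell$. The other factors are compact of pro-order prime to $\ell$. So these representations are semi-simple and acyclic. The same applies to $I_P$ and $J^{\rm act}$. By Theorem \ref{finite} and the Hochschild--Serre spectral sequence,
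\[
H^b(\Gamma)=\Hc^b_{P,S}(G)^{G_P}\qquad(b\le m),
\]
and likewise for $I$.

In the same way, every class in $\Hc^b_{P,S}(I)$ with $b\le m$ comes from the $(J^{\rm act}\times L)$-equivariant cohomology of $Y$. By Proposition \ref{spectral} iii), $\res$ is surjective in these degrees. By part ii) of that proposition and semi-simplicity, it has a $G_P$-equivariant section, where the active factors act trivially on $\Hc^*_{P,S}(I)$. We obtain an equivariant isomorphism
\[
\Hc^*_{P,S}(G)\cong R_G\otimes\Hc^*_{P,S}(I)
\]
in degrees $\le m$. Taking invariants gives i).

The maps $\res$ are compatible with enlarging $S$. The group $G(F)$ is the union of the groups $\Gamma$ as $S$ grows, and their cohomology is finite in each degree. So ii) follows by passing to the inverse limit.
\end{proof}

\begin{example}
Let $G=\Sp_{2g}$, and let $I$ be the quaternion unitary group of a superspecial point of $\mathcal A_g\otimes\FF_p$. One interchange suffices, and $\ell$ is good if it does not divide $p\prod_{i\le g}(p^{2i}-1)$. In degrees less than $\lfloor g/2\rfloor$ the cohomology of $\Sp_{2g}(\QQ)$ is then free over the ring generated by $\lambda_1,\dots,\lambda_g$ with the relations
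\[
(1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots+(-1)^g\lambda_g)=1 .
\]
The quotient is the cohomology of $I(\QQ)$.
\end{example}

\subsection{All coefficients}
Fix a compact open subgroup $\prod K_q$ of $G(\Af)$ and use its factors as levels. As $S$ runs over the finite sets disjoint from $P$, Theorem \ref{finite} and the Milnor exact sequence give
\[
\Hc^b_P(G):=H^b\bigl(G(F),C^\infty(G_P,\Lambda)\bigr)=\varprojlim_S\Hc^b_{P,S}(G)\qquad(b\le m).
\]
Recall that $\Hc^*(G)=\varinjlim_P\Hc^*_P(G)$. The terms of \eqref{SS} are finite-dimensional, so both limits are exact on it. For each admissible interchange we get a spectral sequence
\begin{equation}\label{SSlim}
E_2^{a,j}=R_G^a\otimes\Hc^j(I)\Longrightarrow\Hc^{a+j}(G)\qquad(a+j\le m).
\end{equation}
We shall use the other period map to prove that it degenerates.

\begin{theorem}\label{germ}
For every prime $\ell$ and every form $G$, the ring $\Hc^*(G)$ is free over $R_G$ through degree $m-1$. In these degrees the ring $\overline\Hc^*(G)$ is, up to isomorphism, independent of $G$.
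\end{theorem}
\begin{proof}
By Lemma \ref{chains} it is enough to show that $\res\colon\Hc^b(G)\to\Hc^b(I)$ is surjective for $b<m$. We use induction on $b$, for all admissible interchanges at once. The case $b=0$ is clear.

Choose classes $\alpha_i\in\Hc^{<b}(G)$ lifting a homogeneous basis of $\Hc^{<b}(I)$. By induction they also lift a basis of $\overline\Hc^{<b}(G)$, and the rows $j<b$ of \eqref{SSlim} consist of permanent cycles.

Suppose that $\res$ is not surjective in degree $b$. Then some differential leaving $E^{0,b}$ is non-zero. Its value is represented by a sum $\sum c_i\otimes\res(\alpha_i)$ with $c_i\in R_G^a$ not all zero. Thus $\sum c_i\alpha_i$ has filtration greater than $a$. That part of $\Hc^{b+1}(G)$ is spanned by products $c'\alpha_i$ with $\deg c'>a$. So, changing notation, we have a non-trivial relation
\begin{equation}\label{relation}
\sum c_i\alpha_i=0,\qquad c_i\in R_G,
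\end{equation}
of degree $b+1\le m$. It already holds in $\Hc^*_P(G)$ for some $P$.

By Lemma \ref{chains} i) there is an interchange of $G$ at a prime $q\notin P$ whose active places are all unsplit. Let $I'$ be its partner, and let $M$, $Y$ and $\Sigma'$ now refer to this interchange. The classes in $\Hc^*_P(G)$ are $G_q$-equivariant, because $q\notin P$. Pull them back along
\[
\Theta\colon\pi'^{-1}(\Sigma')\times Y\longrightarrow X .
\]
The first factor is a $G_q$-torsor over $\Sigma'$. Applying the K\"unneth formula for each $S$ and passing to the limit, we get in degrees $\le m$ a ring homomorphism
\[
\psi\colon\Hc^*_P(G)\longrightarrow H^*(\Sigma')\otimes\Hc^*(I').
\]
By Theorem \ref{known} iv) we have $\psi(c)=c\otimes1$ for tautological $c$. Moreover, for a point $x$ over $\Sigma'$,
\[
\psi(\alpha_i)\equiv1\otimes\res_x(\alpha_i)\pmod{H^{>0}(\Sigma')\otimes\Hc^*(I')} .
\]
The $\res_x(\alpha_i)$ are linearly independent, by the induction hypothesis for the interchange at $q$ and Proposition \ref{spectral} ii).

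Let $a$ now be the least degree of a non-zero $c_i$ in \eqref{relation}. Applying $\psi$ and taking the component in $H^a(\Sigma')\otimes\Hc^*(I')$ gives
\[
\sum_{\deg c_i=a}c_i\otimes\res_x(\alpha_i)=0 .
\]
Since $H^a(\Sigma')=R^a_G$, this is a contradiction.
\end{proof}

\end{document}
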